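\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Is}{\mathfrak{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ru}[1]{(\mathrm{R}_{#1})}
\newcommand{\eps}{\varepsilon}
\def\L{\Lambda}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}{Theorem}[section]

\def\proof{\noindent{\bfseries Proof. }}
\def\endproof{\mbox{\ \rule{.1in}{.1in}}\medskip}

\begin{document}

\title{{\bf Infinitely many hard spheres out of equilibrium: a global existence result}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
Abstract:
We construct global weak solutions for the Newtonian dynamics of infinitely many elastic hard spheres, in every dimension $d\ge2$ and at every density below close packing. The initial law is any translation invariant law of finite specific entropy. Each sphere moves by free flights and binary collisions outside a closed null set of times, at which it belongs to an infinite cluster of touching spheres. The proof uses the specific entropy twice: it keeps the limit of an approximate dynamics locally absolutely continuous, and it bounds the density of the errors of that dynamics. We also prove a weak--strong uniqueness theorem. For perturbations of equilibrium of size $\eps$ extending over the whole space, at any activity, the solution is unique and has no exceptional time up to times of order $\log(1/\eps)$.
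\end{quote}

\section{Introduction}

Consider infinitely many spheres of unit diameter in $\R^d$, $d\ge2$, with centres $q_i$ and velocities $v_i=\dot q_i$. They fly freely until two of them touch, and then the velocities jump according to
\begin{equation}\label{eq:1}
v_i'=v_i-\big((v_i-v_j)\cdot\omega\big)\,\omega,\qquad
v_j'=v_j+\big((v_i-v_j)\cdot\omega\big)\,\omega,\qquad \omega=q_i-q_j .
\end{equation}
Do these rules define a motion for all times, at positive density and away from equilibrium? The question was left open by the work of Lanford \cite{La75} and Alexander \cite{Al76}. Two things can go wrong. Energy may arrive from infinity in finite time. The spheres may also run into a multiple collision, or an accumulation of collisions, where \eqref{eq:1} prescribes nothing.

We answer the existence question for translation invariant initial laws, in a class of weak solutions comparable to those of Leray \cite{Le} for the Navier--Stokes equations. The only assumption is that the initial law has {\it finite specific entropy}. In Theorem \ref{mainTH} we construct a global motion in which each sphere obeys \eqref{eq:1} literally, except on a closed null set of times at which it belongs to an infinite cluster of touching spheres. If one may discard an arbitrarily small density of spheres, there is a global motion with no exceptional time at all (Theorem \ref{removalTH}). As long as one weak solution satisfies a Ruelle bound, it has no exceptional time and it is the only weak solution (Theorem \ref{uniqTH}). Near equilibrium this is the case for arbitrarily long times, at any activity (Theorem \ref{ruelleTH}).

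Here is a simple example. Take any periodic sphere packing and dilate the set of its centres slightly. Displace the centres independently and uniformly in small balls, give them independent velocities with a common bounded density of finite variance, and shift the whole configuration uniformly in a period cell. The resulting law has finite specific entropy. Its density may be as close to close packing as one wishes, and its velocities may have polynomial tails.\\

We now recall what is known. For particles interacting through pair forces, non-equilibrium dynamics was constructed in \cite{La68,DF} for $d=1$, in \cite{FD} for $d=2$, and in \cite{CMP} for $d=3$ and bounded potentials. The result closest to ours in spirit is that of Siegmund-Schultze \cite{SS}, who obtained solutions in any dimension for translation invariant laws of finite specific energy. The idea of controlling trajectories by stationarity and mean energy, used in Section \ref{sec:limit}, is his. For elastic hard spheres an energy bound is not enough, since it does not even keep three spheres from colliding at once.

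In equilibrium, the invariance of the measure supplies estimates at all times \cite{La75,MPP}. In this way Alexander \cite{Al76} proved almost sure existence for hard spheres, and uniqueness among solutions with limited growth of velocities and crowding at infinity. Out of equilibrium, Lanford's estimate \cite{La75} controls the correlation functions during a fraction of the mean free time. The BBGKY hierarchy of the infinite system was solved on such a time interval by Gerasimenko and Petrina \cite{GP}. It has been solved globally in dimension one and for local perturbations of equilibrium; see the survey \cite{GG}. The long time results of \cite{DHM} concern finite systems whose volume fraction tends to zero. To our knowledge, for $d\ge2$ and fixed density, no existence result went beyond Lanford's time when the departure from equilibrium fills the whole space.\\

Our starting point is the entropy method by which Dereudre and R\oe lly \cite{DR} solved lattice systems of stochastic differential equations with non-regular drift. They bound the specific entropy of stationary approximations, use the compactness of its level sets \cite{GZ} to obtain a locally absolutely continuous limit, and identify this limit through an entropy balance. There is no noise in \eqref{eq:1}, hence no Girsanov formula, but both steps have counterparts.

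\noindent {\it i}) Liouville's theorem bounds the specific entropy at each fixed time. In the limit, every {\it finite} group of spheres therefore avoids the null set of states leading to a singularity.

\noindent {\it ii}) Our approximate dynamics removes the spheres which are too fast or too close to a triple contact. We cannot estimate the probability of these events directly. Instead we show that each removal lowers the relative entropy by a large amount. Since only a finite entropy per unit volume is available, removals are rare.

Let us state the limits of the result. For a general initial law we do not prove that exceptional times are absent, that the energy inequality is an equality, or that the solution is unique. We obtain these three properties only under the hypothesis of Theorem \ref{uniqTH}.\\

Section 2 gives the definitions and the results. Section \ref{PMT} contains the construction. Section \ref{sec:uniq} deals with uniqueness, and Section \ref{sec:ruelle} with the propagation of the Ruelle bound.

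\section{Framework and main results}

\subsection{State spaces}

A {\it configuration} is a set $\gamma$ of points $p=(x,v)\in\R^d\times\R^d$ whose positions are at mutual distances at least $1$. The space $\Gamma$ of configurations carries the vague topology. We also use configurations on the torus $\T_L$ of large integer side $L$. The word {\it stationary} always refers to translations of $\R^d$. For a stationary law $\mu$ on $\Gamma$, let $\rho(\mu)$ be the mean number of centres in $[0,1)^d$, and $e(\mu)$ the mean of $\sum|v|^2$ over these centres.

For $\eta\in[0,1]$, join two centres when their distance is at most $1+\eta$. The connected components are the {\it $\eta$-clusters}. For $\eta=0$ we call them {\it contact clusters}. We write $\kappa(\eta)$ for the volume of $\{1\le|x|\le1+\eta\}$, so that $\kappa(\eta)\le C\eta$.

Let $0<T\le\infty$. A {\it motion} on $[0,T)$ is a countable set $X=\{q_i\}$ of paths in $H^1_{\rm loc}([0,T),\R^d)$ such that $|q_i(t)-q_j(t)|\ge1$ for $i\neq j$, and such that each bounded set is visited by finitely many paths during each compact time interval. Its state at time $t$ is $X(t)=\{(q_i(t),v_i(t))\}$, provided the right derivatives $v_i(t)$ exist. A time $t$ is {\it regular} for the sphere $i$ if one of the following holds.
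\begin{itemize}
\item The sphere touches no other one at time $t$, and $q_i$ is affine near $t$.
\item We have $t>0$ and the contact cluster of $i$ is a pair $\{i,j\}$. Near $t$ both paths are affine on each side of $t$, and the velocities jump by \eqref{eq:1}, with $(v_i-v_j)\cdot\omega<0$ before the jump.
\end{itemize}
A motion is {\it classical} if all times are regular for all spheres. Each sphere then has finitely many collisions in each compact time interval.

We use two standard facts about finitely many spheres in $\R^d$ or $\T_L$.
\begin{itemize}
\item[(F1)] (Alexander \cite{Al75}; see also \cite{CIP}, Chapter 4.) Lebesgue almost every configuration of $k$ spheres is the initial state of a classical motion, defined for all positive and negative times. The resulting flow $\Phi_t$ preserves Lebesgue measure and kinetic energy.
\item[(F2)] A finite classical motion is determined by its initial state, and its paths depend continuously on this state, uniformly on compact time intervals. Indeed it is made of finitely many transversal binary collisions.
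\end{itemize}

Let $X$ be a stationary random motion, and let $f_i\ge0$ be a quantity attached to the sphere $i$ in a translation covariant way. Its mean per unit volume is
$$
\av{f}:=E\sum_{i:\,q_i(0)\in[0,1)^d}f_i .
$$
The {\it density} of a covariant set $A$ of spheres is $\av{\one_A}$. We use Campbell's formula and the mass transport principle without further comment. In particular $q_i(0)$ may be replaced by $q_i(t)$ in this definition, and $\av{\sum_jg_{ij}}=\av{\sum_jg_{ji}}$ for covariant $g_{ij}\ge0$. We also need an elementary geometric fact.
\begin{itemize}
\item[(G)] The $r$-neighbourhood of a curve of length $\ell$ has volume at most $C_r(1+\ell)$. It meets at most $C_r(1+\ell)$ cubes of the unit grid, and contains at most $C_r(1+\ell)$ centres of a configuration.
\end{itemize}

\subsection{Specific entropy}

Let $M(v)=\pi^{-d/2}e^{-|v|^2}$. Other temperatures are obtained by changing the unit of time. When $\L$ is a cube or a torus, we equip the finite subsets of $\L\times\R^d$ with the measure $\lambda=\sum_{k\ge0}\frac1{k!}(dx\,M(v)dv)^{\otimes k}$. For $g\ge0$ it satisfies
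\begin{equation}\label{eq:split}
\int\sum_{\xi\subset\gamma}g(\gamma\setminus\xi,\xi)\,\lambda(d\gamma)=\iint g(\gamma,\xi)\,\lambda(d\gamma)\lambda(d\xi).
\end{equation}
Our reference law is the Poisson law $e^{-|\L|}\lambda$. If the restriction of a law $\mu$ to $\L$ has density $f$ with respect to $\lambda$, its relative entropy is
$$
\I_\L(\mu)=|\L|+\int f\log f\,d\lambda\ \ge0 .
$$
Otherwise $\I_\L(\mu)=+\infty$. This quantity increases with $\L$, and it is lower semicontinuous for weak convergence of the restrictions. The {\it specific entropy} of a stationary law is (see \cite{GZ})
$$
\Is(\mu):=\lim_{|\L|\to\infty}\frac{\I_\L(\mu)}{|\L|}=\sup_\L\frac{\I_\L(\mu)}{|\L|},
$$
where $\L$ runs over cubes. The entropy inequality applied to $\frac12\sum|v|^2$ shows that $\Is(\mu)<\infty$ implies $e(\mu)<\infty$.

\subsection{Results}

\begin{Definition}
A {\em weak solution} on $[0,T)$ with initial law $\mu$ is a stationary random motion $X$ with $X(0)\sim\mu$ and the following properties.
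\begin{itemize}
\item[\rm(W1)] Almost surely, for all $i$ and $t$, either $t$ is regular for $i$, or the contact cluster of $i$ at time $t$ is infinite.
\item[\rm(W2)] For each fixed $t$, almost surely no two spheres touch at time $t$.
\item[\rm(W3)] For each $t$, the law $\mu_t$ of $X(t)$ satisfies $e(\mu_t)\le e(\mu)<\infty$.
\end{itemize}
\end{Definition}

The regular times of a sphere form an open set. By (W1), (W2) and Fubini's theorem, its complement is almost surely Lebesgue negligible.

Our solution will also satisfy the Liouville equation across the exceptional times. A {\it test function} is a finite sum
$$
F(\gamma)=\sum_k\ \sum_{p_1,\dots,p_k\in\gamma\ \rm distinct}\varphi_k(p_1,\dots,p_k)
$$
which is unchanged when \eqref{eq:1} is applied to a touching pair of $\gamma$. Here the $\varphi_k$ and their position gradients are bounded and continuous, and vanish when one of the positions leaves a bounded set. We put $\mathcal LF=\sum_{(x,v)\in\gamma}v\cdot\nabla_xF$.

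\begin{Theorem}\label{mainTH}
Let $\mu$ be a stationary law on $\Gamma$ with $\Is(\mu)<\infty$. Then there is a weak solution $X$ on $[0,\infty)$ with initial law $\mu$. For every $t$ it satisfies $\Is(\mu_t)\le\Is(\mu)$ and, for every test function $F$,
\begin{equation}\label{eq:liouville}
F(X(t))=F(X(0))+\int_0^t\mathcal LF(X(s))\,ds\qquad a.s.
\end{equation}
\end{Theorem}

The approximations used in the proof are of independent interest.

\begin{Theorem}\label{removalTH}
For each integer $n\ge n_0(d)$ there is an explicit, deterministic and translation covariant rule for removing spheres at a discrete set of times, with the following property. For every $\mu$ as in Theorem \ref{mainTH}, the spheres which are present almost surely move classically for all times. The density of the spheres removed during the whole of $[0,\infty)$ is at most $12(\Is(\mu)+1)/\log n$.
\end{Theorem}

Let $z,b>0$. A law satisfies the {\it Ruelle bound} $\Ru{z,b}$ if, for every $k$, its $k$-th factorial moment measure has a Lebesgue density bounded by $\prod_{i=1}^kze^{-b|v_i|^2}$. Its density in $\L$ with respect to $\lambda$ is then at most $\prod_{(x,v)\in\gamma}ze^{-b|v|^2}/M(v)$, so that
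\begin{equation}\label{eq:Rent}
\I_\L\le C(z,b)\,|\L| .
\end{equation}
By Fatou's lemma, $\Ru{z,b}$ is stable under convergence in law.

\begin{Theorem}\label{uniqTH}
Let $X$ be a weak solution on $[0,T)$ such that $\mu_t$ satisfies $\Ru{z,b}$ for all $t<T$. Then $X$ is classical, $e(\mu_t)$ is constant, and $X$ is almost surely a measurable function of $X(0)$. Every weak solution on $[0,T)$ with the same initial law has the same law as $X$.
\end{Theorem}

No growth condition and no entropy bound is imposed on the competing solution.

Let $\zeta,\eps>0$. Consider random configurations on $\T_L$ with density $\zeta^{|\gamma|}e^{U_L(\gamma)}$ with respect to $\lambda$, where
\begin{equation}\label{eq:close}
|U_L(\gamma\cup\{(x,v)\})-U_L(\gamma)|\le\eps(1+|v|^2)
\end{equation}
whenever $\gamma\cup\{(x,v)\}$ is a configuration. Extend them periodically and shift them uniformly. We say that $\mu$ is {\it $\eps$-close to equilibrium at activity $\zeta$} if it is a limit in law of such configurations along a sequence $L\to\infty$. Examples are given by a bounded finite range potential of size $O(\eps)$, or by periodic profiles of activity, mean velocity and temperature, of amplitude $O(\eps)$ and of any integer period. In general such laws are singular with respect to every equilibrium state.

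\begin{Theorem}\label{ruelleTH}
Let $\mu$ be stationary. In each of the following cases there is a weak solution on $[0,T)$ with initial law $\mu$ to which Theorem \ref{uniqTH} applies.
\begin{itemize}
\item[\rm(i)] $\mu$ satisfies $\Ru{z,b}$, and $T=c(d,b)/z$.
\item[\rm(ii)] $\mu$ is a hard sphere Gibbs measure with independent velocities of law $M$, and $T=\infty$.
\item[\rm(iii)] $\mu$ is $\eps$-close to equilibrium at activity $\zeta$, with $\eps\le\eps_0(d,\zeta)$, and $T=c(d,\zeta)\log(1/\eps)$.
\end{itemize}
\end{Theorem}

The estimate behind (i) is Lanford's, and existence in (ii) is Alexander's theorem. In these two cases our contribution is uniqueness among all weak solutions. Case (iii) requires neither low density nor spatial mixing.

\section{Proof of the main Theorem \ref{mainTH}}\label{PMT}

In Section \ref{sec:scheme} we define the approximate dynamics. In Section \ref{sec:entropy} we establish its entropy balance, which proves Theorem \ref{removalTH}. In Section \ref{sec:limit} we pass to the limit. Constants $C$ depend only on $d$.

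\subsection{An approximate dynamics with removals}\label{sec:scheme}

As in the usual proof of (F1), we cut time into steps so short that only isolated binary collisions should occur. Fix a large integer $n$. Put $t_n=0$ and, for $j\ge n$,
$$
t_{j+1}=t_j+1/j,\qquad\eta_j=3j^{-3/4}\le1 .
$$
Note that $t_j\to\infty$. Immediately after time $t_j$ we do the following.
\begin{enumerate}
\item Remove the spheres whose speed exceeds $j^{1/4}$.
\item Among the others, remove all $\eta_j$-clusters with at least three elements.
\item Let each remaining cluster evolve on its own until $t_{j+1}$.
\end{enumerate}
The remaining clusters have one or two elements. By conservation of energy their speeds stay below $\sqrt2j^{1/4}$, so each sphere moves by less than $\eta_j/2$ during the step. Hence different clusters do not meet. The third operation is therefore the true hard sphere evolution of the remaining spheres, and each of them collides at most once during the step.

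We denote this dynamics by $X^n$, and by $X^n(t)$ the configuration of the spheres present at time $t$. A sphere removed at the step $t_j$ still belongs to $X^n(t_j)$. The same definition makes sense on $\T_L$.

During one step, the fate of a sphere is determined by the spheres within distance $4$. By induction the dynamics is {\it local}: for given $n$ and $t$ there is $r<\infty$ such that, up to time $t$, each sphere moves by at most $r$, and its history depends only on the initial configuration within distance $r$.

\subsection{Removals are paid for with entropy}\label{sec:entropy}

Put $\alpha=\frac1{12}\log n$. The next lemma is the central estimate.

\begin{Lemma}\label{torus}
Start $X^n$ on $\T_L$ from a law of finite entropy. Let $\I(t)$ be the entropy $\I_{\T_L}$ of the law of $X^n(t)$, and $N(t)$ the number of spheres removed before $t$. For $n\ge n_0(d)$ and all $t$,
$$
\I(t)+\alpha\,E\,N(t)\le\I(0)+Cn^{-1/4}L^d .
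$$
\end{Lemma}

\proof
By (F1), the hard sphere flow preserves the restriction of $\lambda$ to configurations. So the entropy is constant between removals. Consider the removal at time $t_j$. Let $\gamma$ be the configuration before it, with density $f$ of finite entropy. Let $\gamma^-$ be the removed part and $\gamma'=\gamma\setminus\gamma^-$. By \eqref{eq:split}, $\gamma'$ has a density $f'$.

Call {\it group} either a single sphere of speed larger than $j^{1/4}$, or an $\eta_j$-connected configuration of at least three spheres. Let $\mathcal D$ be the class of finite disjoint unions of groups, the empty set included. Then $\gamma^-\in\mathcal D$. By Jensen's inequality and \eqref{eq:split},
\begin{align}
E\big[\log f'(\gamma')-\log f(\gamma)+\alpha|\gamma^-|\big]
&\le\log\int f'(\gamma\setminus\gamma^-)\,e^{\alpha|\gamma^-|}\,\lambda(d\gamma)\nonumber\\
&\le\log\int\sum_{\xi\subset\gamma,\ \xi\in\mathcal D}f'(\gamma\setminus\xi)\,e^{\alpha|\xi|}\,\lambda(d\gamma)\nonumber\\
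&=\log\int_{\mathcal D}e^{\alpha|\xi|}\,\lambda(d\xi).\label{eq:jensen}
\end{align}
The right hand side no longer involves the unknown law $f$. Let $S$ be the integral of $e^{\alpha|\xi|}$ over single groups. Iterating \eqref{eq:split}, we see that the unions of $m$ groups contribute at most $S^m/m!$. Hence \eqref{eq:jensen} is at most $S$.

A connected group of $k$ spheres contains a spanning tree. There are $k^{k-2}\le e^kk!$ such trees, and each edge confines one relative position to a set of volume $\kappa(\eta_j)$. Therefore
$$
S\le L^d\Big(e^\alpha\int_{|v|>j^{1/4}}M(v)\,dv+\sum_{k\ge3}e^{(\alpha+1)k}\kappa(\eta_j)^{k-1}\Big).
$$
For $n\ge n_0(d)$ we have $e^{\alpha+1}\kappa(\eta_j)\le Cn^{1/12-3/4}\le1/2$. Thus
$$
S\le Ce^{3\alpha}j^{-3/2}L^d=Cn^{1/4}j^{-3/2}L^d .
$$
The left hand side of \eqref{eq:jensen} is the increment of the entropy plus $\alpha E|\gamma^-|$. We sum over the steps and use $\sum_{j\ge n}j^{-3/2}\le Cn^{-1/2}$.
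\endproof

\begin{Proposition}\label{balance}
Start $X^n$ in $\R^d$ from a stationary law $\mu$ with $\Is(\mu)<\infty$. Almost surely the spheres which are present move classically. If $\mu^n_t$ is the law of $X^n(t)$ and $\rho^n_t$ the density of the spheres removed before $t$, then
\begin{equation}\label{eq:balance}
\Is(\mu^n_t)+\frac{\log n}{12}\,\rho^n_t\le\Is(\mu)+Cn^{-1/4}.
\end{equation}
\end{Proposition}

\proof
Fix $n$ and $t$, and let $r$ be the range given by locality. Place on $\T_L$ the initial spheres whose centres lie in $[0,L-1)^d$. They do not overlap, and their entropy on the torus is at most $L^d\Is(\mu)+L^d-(L-1)^d$.

Let $\L=[2r,L-1-2r)^d$. The state in $\L$ at time $t$, and the history of the spheres starting in $\L$, are the same on the torus and in $\R^d$. Lemma \ref{torus} gives
$$
\I_\L(\mu^n_t)+\alpha|\L|\rho^n_t\le L^d\big(\Is(\mu)+Cn^{-1/4}\big)+dL^{d-1}.
$$
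Dividing by $L^d$ and letting $L\to\infty$ proves \eqref{eq:balance}.

On the torus the law is absolutely continuous before and after each removal. By (F1), almost surely there is no grazing collision and no contact at a time $t_j$. By locality and stationarity the same is true in $\R^d$.
\endproof

Since $\Is\ge0$, Theorem \ref{removalTH} follows by letting $t\to\infty$ in \eqref{eq:balance}.

\subsection{The limit points are weak solutions}\label{sec:limit}

We state the compactness result in a form which will serve again in Section \ref{sec:ruelle}. In a {\it pruned motion}, some spheres may be removed, and those which are present move classically. The path of a removed sphere is continued as a constant, and is ignored by the other spheres.

\begin{Proposition}\label{compact}
Let $X^n$ be stationary pruned motions on $[0,T)$, let $\mu^n_t$ be the law of $X^n(t)$, and let $h<\infty$. Assume that
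\begin{itemize}
\item[\rm(a)] $\mu_0^n\to\mu$ weakly, and $\limsup_n\sup_te(\mu^n_t)\le e(\mu)<\infty$;
\item[\rm(b)] the density of the spheres which are ever removed tends to $0$;
\item[\rm(c)] $\limsup_n\I_\L(\mu^n_t)\le h|\L|$ for every $t$ and every cube $\L$.
\end{itemize}
Then there is a weak solution $X$ with initial law $\mu$ such that, along a subsequence, $\mu^n_t\to\mu_t$ for every $t$. It satisfies $\Is(\mu_t)\le h$ and \eqref{eq:liouville}.
\end{Proposition}

\proof
{\it Step 1: tightness.} Divide $\R^d$ into equal cubic cells of diameter $1/2$, and label each sphere by its initial cell. Each label carries at most one path, together with a flag saying whether the sphere is ever removed. By (a), $E\int_0^t|\dot q^n_i|^2ds$ is bounded in $n$ for each label $i$ and each $t<T$. So the paths are tight for locally uniform convergence, an empty cell being represented by an isolated point.

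Let $T_m\uparrow T$ with $T_m<T$, and let $B_m$ be the open ball of radius $m$ about the origin. Let $K^n_m$ be the least integer $K$ such that all paths of $X^n$ visiting $B_m$ during $[0,T_m]$ start in $B_K$. Write $\ell_i$ for the length of a path on $[0,T_m]$. By (G) and (a), for $K\ge1$ the expected number of paths with $\ell_i>K$ which visit $B_m$ is at most
$$
C_m\av{(1+\ell)\one_{\ell>K}}\le\frac{2C_m}{K}\av{\ell^2}\le\frac{2C_mT_m^2}{K}\sup_te(\mu^n_t).
$$
Thus $(K^n_m)_n$ is tight for each $m$.

By Skorokhod's theorem we may assume that, along a subsequence, all paths, flags and variables $K_m^n$ converge almost surely. By (b) the limiting flags vanish. Consequently, almost surely:
\begin{itemize}
\item[$(*)$] for each $m$, the paths of all the $X^n$ which visit $B_m$ during $[0,T_m]$ have their labels in one finite set, and for large $n$ none of these spheres is removed.
\end{itemize}
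The limiting paths therefore form a locally finite family without overlap. They are in $H^1_{\rm loc}$ by lower semicontinuity and Fatou's lemma. So they form a motion $X$.

Let $g\ge0$ be a bounded continuous function of a path which vanishes when the starting point leaves a bounded set. Then $\sum_ig(q_i^n)\to\sum_ig(q_i)$. The translation invariance of the Laplace functionals passes to the limit, and $X$ is stationary.

\smallskip
{\it Step 2: the state at a fixed time.} Fix $t$ and a cube $\L$. By stationarity, almost surely no centre of $X$ lies on $\partial\L$ at time $t$. So the finite set of centres in $\L$ converges. By (c) and lower semicontinuity, its limit has finite entropy with respect to a Poisson process of positions. This proves (W2).

Each sphere of $X$ is thus separated from all others by a positive gap during some neighbourhood of $t$. By $(*)$ the same holds in $X^n$ for large $n$, on a fixed neighbourhood. There $q^n_i$ is affine. Hence $q_i$ is affine near $t$, and $v^n_i(t)\to v_i(t)$.

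It follows that $X^n(t)\to X(t)$ in $\L$ almost surely, velocities included. In particular $X(0)\sim\mu$. Fatou's lemma gives (W3), and lower semicontinuity gives $\I_\L(\mu_t)\le h|\L|$.

\smallskip
{\it Step 3: finite clusters move classically.} By Step 2, $\mu_s$ is locally absolutely continuous. So almost surely, for all rational $s$, the states at time $s$ converge and every finite subset of $X(s)$ belongs to the set of full measure in (F1). We work on this event.

Let $t>0$ be arbitrary, and let $\mathcal C$ be a finite contact cluster of $X$ at time $t$. By continuity and local finiteness there are rationals $s<t<s'$ such that $\mathcal C$ is separated from all other spheres by a positive gap during $[s,s']$. By $(*)$, for large $n$ the spheres of $X^n$ with the same labels form an isolated classical system during $[s,s']$. Their states at time $s$ converge to a state covered by (F1). By (F2) their paths converge to the classical motion issued from that state. So $t$ is regular for the spheres of $\mathcal C$. The time $t=0$ was treated in Step 2, and (W1) is proved.

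\smallskip
{\it Step 4: the Liouville equation.} A test function does not jump at a collision. By $(*)$, the identity \eqref{eq:liouville} therefore holds for $X^n$ when $n$ is large. By Step 2, $F(X^n(s))$ and $\mathcal LF(X^n(s))$ converge almost surely for each $s$. A bounded region contains a bounded number of spheres, so (a) bounds $E|\mathcal LF(X^n(s))|^2$ uniformly in $n$ and $s$. The time integrals thus converge in $L^1$, and \eqref{eq:liouville} follows.
\endproof

We apply this to the dynamics of Section \ref{sec:scheme}. Collisions conserve the energy of each pair and removals decrease the energy, so (a) holds. Inequality \eqref{eq:balance} gives (b), and also (c) with $h=\Is(\mu)$. This proves Theorem \ref{mainTH}.

\section{On uniqueness}\label{sec:uniq}

In this section we prove Theorem \ref{uniqTH}. Constants depend on $d$, $z$ and $b$. Put $\psi(u)=u(1+\log_+(1/u))$. This function is nondecreasing, and $\psi(Cu)\le C\psi(u)$ for $C\ge1$.

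\subsection{Consequences of the Ruelle bound}

Consider a time interval $[t,t+\delta]\subset[0,T)$ with $\delta\le1$. The part of a path corresponding to this interval is called its {\it arc}, and $\ell_i$ denotes the length of the arc of $i$ in $X$.

\begin{Lemma}\label{moments}
There is $\eta_0\in(0,1]$ with the following property. Let $\sigma_i(t)$ be the cardinality of the $\eta_0$-cluster of $i$ in $X(t)$. For every set $A$ of spheres which is jointly stationary with $X$ and has density at most $u$,
\begin{equation}\label{eq:ui}
\av{\one_A|v(t)|^2}+\av{\one_A\,\sigma(t)}\le C\psi(u).
\end{equation}
For every $\eta\le1$, the spheres whose $\eta$-cluster in $X(t)$ has at least three elements have density at most $C\eta^2$, and
\begin{equation}\label{eq:fast}
\av{(1+\ell)\one_{\ell>\eta/2}}\le Ce^{-c\eta^2/\delta^2}.
\end{equation}
\end{Lemma}

\proof
Let $z_1=z\int e^{-b|v|^2}dv$. By counting spanning trees, the spheres whose $\eta$-cluster has at least $k\ge2$ elements have density at most
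$$
z_1^k\,\frac{k^{k-2}}{(k-1)!}\,\kappa(\eta)^{k-1}\le C(C\eta)^{k-1}.
$$
This gives the bound for $k=3$, and $\av{e^{\sigma(t)}}\le C$ when $\eta_0$ is small. Also $\av{e^{b|v(t)|^2/2}}\le C$. If $A$ has density $u>0$, Jensen's inequality gives $\av{\one_Af}\le u\log(\av{e^f}/u)$, and \eqref{eq:ui} follows. Jensen's inequality in time gives $\av{e^{b\ell^2/(2\delta^2)}}\le C$, which implies \eqref{eq:fast}.
\endproof

Call a sphere {\it fast} if $\ell_i>\eta/2$. Given a set of {\it sources} which contains all fast spheres, call a sphere {\it exposed} if its centre at time $t$ is within distance $2$ of an arc of a source. Sources are themselves exposed. We shall use the following observation twice.
\begin{itemize}
\item[(I)] An $\eta$-cluster of $X(t)$ with no exposed member touches no other sphere during $[t,t+\delta]$.
\end{itemize}
Indeed its members move by at most $\eta/2$, so they cannot reach a source. Any other sphere outside the cluster starts at distance more than $1+\eta$ from them, and also moves by at most $\eta/2$.

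\subsection{$X$ is classical and conserves energy}

Take $\eta=\delta^{3/4}$, and take the fast spheres as sources. Let $A$ be the union of the $\eta$-clusters which have at least three elements or an exposed member. By Lemma \ref{moments} and (G), the density of $A$ is at most $C\eta^2+Ce^{-c/\sqrt\delta}\le C\delta^{3/2}$.

By (I) and (W1), the other clusters move classically during $[t,t+\delta]$, and each of them conserves its energy. With \eqref{eq:ui} we get
$$
|e(\mu_{t+\delta})-e(\mu_t)|\le C\psi(\delta^{3/2}).
$$
Divide $[0,s]$ into intervals of length $\delta$. The spheres having a non-regular time in $[0,s]$ have density at most $Cs\delta^{1/2}$, and $|e(\mu_s)-e(\mu)|\le Cs\,\psi(\delta^{3/2})/\delta$. Both bounds vanish as $\delta\to0$.

\subsection{$X$ coincides with every weak solution}

Let $Y$ be a weak solution with the same initial law. We realise $X$ and $Y$ with the same initial state, and conditionally independent given this state. The pair is stationary. We identify spheres through their initial positions, and write $x_i$ and $y_i$ for the two paths of the sphere $i$.

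Let $\tau_i$ be the infimum of the times at which $x_i\ne y_i$. Put $D(t)=\{i:\tau_i<t\}$, and let $u(t)$ be the density of $D(t)$. Near a fixed time $t$, each path is almost surely affine in both motions. So almost surely no $\tau_i$ equals $t$. Hence $u$ is continuous and nondecreasing, with $u(0)=0$.

\begin{Lemma}
Let $u=u(t)$ and $u'=u(t+\delta)$, with $0<\delta\le1$. Then
\begin{equation}\label{eq:step}
u'\le C\,\psi\big(u+\delta^2\psi(u')+e^{-c/\delta^2}\big).
\end{equation}
\end{Lemma}

\proof
Put $D'=D(t+\delta)$ and let $s\in[t,t+\delta)$. The energy density of $Y$ at time $s$ is at most $e(\mu)$, which is that of $X$. The spheres outside $D'$ have the same velocity in both motions. Subtracting their contribution and using \eqref{eq:ui}, we obtain
\begin{equation}\label{eq:energy}
\av{\one_{D'}|\dot y(s)|^2}\le\av{\one_{D'}|\dot x(s)|^2}\le C\psi(u').
\end{equation}
This is the only estimate on $Y$ that we need.

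Let $\bar\ell_i$ be the larger of the lengths of the two arcs of $i$. By \eqref{eq:energy}, $\av{\one_{D'}\bar\ell^{\,2}}\le C\delta^2\psi(u')$. Outside $D'$ we have $\bar\ell=\ell$. Take $\eta=\eta_0$, and take as sources the set $S=D(t)\cup\{\bar\ell>\eta_0/2\}$, each source now having two arcs. By (G) and \eqref{eq:fast}, the set $A$ of exposed spheres of $X(t)$ has density at most
$$
C\av{\one_S(1+\bar\ell)}\le C\big(u+\delta^2\psi(u')+e^{-c/\delta^2}\big).
$$

Consider an $\eta_0$-cluster of $X(t)$ which does not meet $A$. It is finite. All spheres which are not sources have the same state at time $t$ in both motions. So the proof of (I) shows that the cluster is isolated during $[t,t+\delta]$ in $Y$ as well as in $X$. By (W1) and (F2) it has the same evolution in both.

Therefore $D'$ is contained in the union of the clusters which meet $A$, and $u'\le\av{\one_A\sigma(t)}$. We conclude with \eqref{eq:ui}.
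\endproof

We finish with an argument of Osgood type, in the manner of \cite{Yu}. Suppose that $u$ does not vanish identically. For large $r$, let $s(r)$ be the first time at which $u=e^{-r}$. Fix $\theta>0$ with $4C\theta^2<1$, where $C$ is the constant of \eqref{eq:step}. We claim that, for large $r$,
\begin{equation}\label{eq:osgood}
\delta:=s(r)-s(r+2\log r)>\theta/r .
\end{equation}
Otherwise we apply \eqref{eq:step} with $u=e^{-r}r^{-2}$ and $u'=e^{-r}$. For large $r$,
$$
u+\delta^2\psi(u')+e^{-c/\delta^2}\le 2\theta^2e^{-r}/r,
\qquad\psi(2\theta^2e^{-r}/r)\le4\theta^2e^{-r}.
$$
This gives $e^{-r}\le4C\theta^2e^{-r}$, which is false.

Now take $r_0$ large and set $r_{k+1}=r_k+2\log r_k$. Then $r_k=O(k\log k)$, and \eqref{eq:osgood} yields $s(r_0)\ge\theta\sum_k1/r_k=\infty$, a contradiction.

Thus $X=Y$ almost surely. Taking for $Y$ a copy of $X$ shows that the conditional law of $X$ given $X(0)$ is a Dirac mass. Theorem \ref{uniqTH} is proved.

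\section{On the Ruelle bound}\label{sec:ruelle}

It remains to prove Theorem \ref{ruelleTH}.

\subsection{Short times and equilibrium}

The next lemma is Lanford's a priori estimate \cite{La75}. For our approximate dynamics it has a short proof.

\begin{Lemma}\label{lanford}
Suppose that the initial law satisfies $\Ru{z,b}$. Then $\Ru{2z,b/2}$ holds up to the time $\tau=c(d,b)/z$, for the dynamics $X^n$ in $\R^d$ or $\T_L$, and for the true flow on $\T_L$.
\end{Lemma}

\proof
Suppose that $X^n(t_j)$ satisfies $\Ru{z',b'}$, with $z'\le2z$ and $b'\ge b/2$. Removals preserve this bound. Let $t_j+\delta\le t_{j+1}$, and consider $k$ distinct spheres present at time $t_j+\delta$. Let $S\subset\{1,\dots,k\}$ index those which have collided since $t_j$ with a sphere outside these $k$. Their partners are distinct, and the $k+|S|$ spheres have evolved as an isolated system.

We apply the Ruelle bound to this system at time $t_j$, and change variables by its flow, which preserves volume and energy. Given the final state $(x,v)$ of a sphere and the final velocity $v'$ of its partner, the final position of the partner lies in a set of volume at most $C\delta|v-v'|$. Summing over $S$, the $k$-point density at time $t_j+\delta$ is at most
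$$
\prod_{i=1}^kz'e^{-b'|v_i|^2}\Big(1+Cz'\delta\int|v_i-v'|e^{-b'|v'|^2}dv'\Big)
\le\prod_{i=1}^kz'e^{-b'|v_i|^2}e^{Bz\delta(1+|v_i|^2)},
$$
where $B=B(d,b)$. By induction $X^n(t)$ satisfies the Ruelle bound with parameters $ze^{Bzt}$ and $b-Bzt$, as long as $Bzt\le\min(\log2,b/2)$.

On a fixed torus, \eqref{eq:Rent} and Lemma \ref{torus} show that $X^n$ coincides with the true flow with probability tending to one. The bound passes to the limit.
\endproof

Case (i) follows from this lemma, \eqref{eq:Rent} and the construction of Section \ref{PMT}.

For case (ii) we use the Gibbs variational principle \cite{Ge,De}. It states that a stationary law $\nu$ on $\Gamma$ minimises $\Is(\nu)-\rho(\nu)\log\zeta$ if and only if it is a hard sphere Gibbs measure of activity $\zeta$ with independent velocities of law $M$. The solution of Theorem \ref{mainTH} has $\rho(\mu_t)=\rho(\mu)$ and $\Is(\mu_t)\le\Is(\mu)$. So if $\mu$ is a minimiser, every $\mu_t$ is one. Every such Gibbs measure satisfies $\Ru{\zeta,1}$, because the interaction is nonnegative.

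\subsection{The effect of adding a few spheres}

Near equilibrium, the Ruelle bound improves itself. The reason is that it limits the damage caused by adding spheres. For a finite set $\xi$ of points put $w(\xi)=\sum_{(x,v)\in\xi}(1+|v|^2)$.

\begin{Lemma}\label{damage}
Let $\gamma$ be a random configuration on $\T_L$ such that $\Phi_s\gamma$ satisfies $\Ru{z,b}$ for all $s\in[0,t]$. For a nonempty configuration $\xi$ put
$$
W=w\big(\Phi_t(\gamma\cup\xi)\,\triangle\,\Phi_t\gamma\big)
$$
if $\gamma\cup\xi$ has no overlap, and $W=0$ otherwise. There is $K=K(d,z,b)\ge1$ such that, for almost every $\xi$,
$$
E\,e^{\eps W}\le e^{w(\xi)/2}\qquad\text{whenever }0\le\eps\le e^{-K(1+t)}.
$$
\end{Lemma}

\proof
We may assume $t>0$. The proof involves three parameters $m\ge1$, $\eta\le1$ and $\delta\le1$, chosen in this order. Constants $C$ and $C_1$ depend on $d,z,b$, but not on these parameters. Let $0=s_0<\dots<s_J=t$ be equally spaced, with $J=\lceil t/\delta\rceil$.

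\smallskip
{\it Step 1: bounds on the unperturbed motion.} Call {\it animal} a set of unit cubes of $\T_L$ which contains the cubes occupied by $\xi$, and each of whose connected components contains one of them. Cubes sharing a boundary point count as adjacent. An exploration starting from the cubes of $\xi$ shows that there are at most $2^{3^da}$ animals with $a$ cubes.

For an animal $\A$, let $\mathcal E(s,\A)$ be the sum of $|v|^2$ over the spheres of $\Phi_s\gamma$ with centre in $\A$. Let $\mathcal E_j(\A)$ be its time average over $[s_j,s_{j+1}]$ for $j<J$, and let $\mathcal E_J(\A)=\mathcal E(t,\A)$. Let $N_j(\A)$ be the number of pairs of centres of $\Phi_{s_j}\gamma$ in $\A$ at distance at most $1+\eta$.

Expanding the product $\prod(1+e^{b|v|^2/2})$, then using $\Ru{z,b}$ and Jensen's inequality in time, we get
$$
E\,e^{b\,\mathcal E_j(\A)/2}\le e^{C|\A|}.
$$
The graph of close pairs has degree at most some $\Delta=\Delta(d)$. So it contains a matching with at least $N_j(\A)/(2\Delta)$ edges. Summing over all matchings gives
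$$
E\,e^{mN_j(\A)}\le\exp\big(Ce^{2\Delta m}\kappa(\eta)|\A|\big)\le e^{|\A|},
$$
once $\eta$ is small enough in terms of $m$.

Let $\Xi\ge0$ be the least number such that, for all $j$ and all animals $\A$,
\begin{equation}\label{eq:Xi}
\max\Big(\frac b2\,\mathcal E_j(\A),\ mN_j(\A)\Big)\le C_1|\A|+\Xi .
\end{equation}
If $C_1$ is large enough, summing over $j$ and $\A$ gives $E\,e^\Xi\le J+2$. We put $H=\Xi+w(\xi)$. The next two steps are deterministic.

\smallskip
{\it Step 2: the damaged spheres lie in an animal.} Suppose that $\gamma\cup\xi$ has no overlap. Let $x$ and $y$ be the motions issued from $\gamma$ and $\gamma\cup\xi$. For almost every $\xi$, both are almost surely classical, with no contact at the times $s_j$. For $i\in\gamma$, let $\tau_i$ be the infimum of the times at which $x_i\ne y_i$. For $i\in\xi$ put $\tau_i=-1$. Let $D_j=\{i:\tau_i<s_j\}$.

A sphere $i\in\gamma$ with $\tau_i<t$ collides at time $\tau_i$, in one of the two motions, with some sphere $i'$. We have $\tau_{i'}<\tau_i$, since otherwise the same collision would occur in both motions. We choose such an $i'$ and call it the {\it parent} of $i$.

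Let $\A_0$ be the set of cubes occupied by $\xi$. We obtain $\A_{j+1}$ from $\A_j$ by adding all cubes within distance $1$ of an arc described during $[s_j,s_{j+1}]$, in either motion, by a sphere of $D_{j+1}$. The arcs of a sphere of $D_j$ start in $\A_j$. The two arcs of a sphere of $D_{j+1}\setminus D_j$ start at the same point, and they pass at distance at most $1$ from an arc of its parent. By induction on $j$ and on the order of the $\tau_i$, each $\A_j$ is an animal.

Put $a_j=|\A_j|$. At time $s_j$ the spheres of $D_j$ lie in $\A_j$ in both motions, so $|D_j|\le Ca_j$.

\smallskip
{\it Step 3: growth of the animal.} Fix $j<J$. Let $\ell_i$ be the largest length of an arc of $i$ during $[s_j,s_{j+1}]$, and let $Q=\sum_{i\in D_{j+1}}\ell_i^2$. Both motions conserve energy, and they agree outside $D_{j+1}$. So during this step
$$
\sum_{i\in D_{j+1}}|\dot y_i|^2\le\sum_{i\in D_{j+1}\setminus\xi}|\dot x_i|^2+w(\xi).
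$$
By the Cauchy--Schwarz inequality and \eqref{eq:Xi},
\begin{equation}\label{eq:Q}
Q\le\delta^2\big(2\mathcal E_j(\A_{j+1})+w(\xi)\big)\le C\delta^2(a_{j+1}+H).
\end{equation}
As before, $i$ is fast if $\ell_i>\eta/2$. The spheres of $D_{j+1}\setminus D_j$ are of three kinds.
\begin{itemize}
\item The fast ones. Their number is at most $4\eta^{-2}Q$.
\item The slow ones whose parent is fast or belongs to $D_j$. At time $s_j$ they lie within distance $2$ of an arc of the parent. By (G) their number is at most $C(|D_j|+\eta^{-2}Q)$.
\item The slow ones whose parent is slow and does not belong to $D_j$. Each forms with its parent a pair counted by $N_j(\A_{j+1})$, and these pairs are distinct. By \eqref{eq:Xi} their number is at most $Cm^{-1}(a_{j+1}+H)$.
\end{itemize}
By (G) we also have $a_{j+1}\le a_j+C(|D_{j+1}|+Q)$. Together with \eqref{eq:Q}, this gives
$$
a_{j+1}\le Ca_j+C\big(m^{-1}+\delta^2\eta^{-2}\big)(a_{j+1}+H).
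$$
We choose $m$, then $\eta$ as in Step 1, then $\delta$, so that $C(m^{-1}+\delta^2\eta^{-2})\le1/2$. Then $a_{j+1}\le2Ca_j+H$. Since $a_0\le H$, we get $a_J\le(2C+1)^JH$.

\smallskip
{\it Step 4: conclusion.} By conservation of energy and \eqref{eq:Xi},
$$
W\le2|D_J|+2\mathcal E_J(\A_J)+w(\xi)\le C(a_J+H).
$$
So there is $K'=K'(d,z,b)$ such that $\Theta=e^{K'(1+t)}$ satisfies $W\le\Theta(\Xi+w(\xi))$ and $E\,e^\Xi\le\Theta$. If $\eps\Theta^2\le1/2$, Jensen's inequality and $w(\xi)\ge1$ give
$$
E\,e^{\eps W}\le e^{\eps\Theta w(\xi)}\,\Theta^{\eps\Theta}\le e^{\eps\Theta^2w(\xi)}\le e^{w(\xi)/2}.
$$
It suffices to take $K=2K'+1$.
\endproof

\subsection{Long times near equilibrium}

We now prove case (iii). Let $K$ be the constant of Lemma \ref{damage} for $(z,b)=(4\zeta,1/4)$. Assume that $\eps\le e^{-2K}$, and put $T=\frac1{2K}\log(1/\eps)$. Then $\eps\le e^{-K(1+t)}$ for all $t\le T$.

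Run the true flow on $\T_L$ from the density $\zeta^{|\gamma|}e^{U_L(\gamma)}$. By (F1) the density at time $t$ is $f_t(\gamma)=\zeta^{|\gamma|}e^{U_L(\Phi_{-t}\gamma)}$. By \eqref{eq:close}, any two configurations satisfy $|U_L(\gamma)-U_L(\gamma')|\le\eps\,w(\gamma\triangle\gamma')$. The factorial moment density at $\xi$, at time $t$, is therefore
\begin{equation}\label{eq:corr}
\prod_{(x,v)\in\xi}M(v)\ \int f_t(\gamma\cup\xi)\,\lambda(d\gamma)\ \le\ \prod_{(x,v)\in\xi}\big(\zeta M(v)\big)\ E\,e^{\eps W}.
\end{equation}
Here $\gamma$ has density $f_t$ in the expectation, and $W$ is defined as in Lemma \ref{damage} for the backward flow.

Suppose that $\Ru{4\zeta,1/4}$ holds on $[0,t]$, with $t\le T$. The Ruelle bound is invariant under reversal of the velocities, so Lemma \ref{damage} applies to the backward flow. It bounds \eqref{eq:corr} by
$$
\prod_{(x,v)\in\xi}\zeta e^{-|v|^2}e^{(1+|v|^2)/2}\le\prod_{(x,v)\in\xi}2\zeta e^{-|v|^2/2}.
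$$
Thus the better bound $\Ru{2\zeta,1/2}$ holds at time $t$.

At time $0$ this better bound holds because $W\le w(\xi)$ and $\eps\le1/2$. If it holds on $[0,t]$, Lemma \ref{lanford} gives $\Ru{4\zeta,1/4}$ on $[0,t+\tau]$, with $\tau=\tau(d,\zeta)>0$. By the previous paragraph the better bound then holds up to $\min(t+\tau,T)$. By induction, $\Ru{2\zeta,1/2}$ holds on $[0,T]$, uniformly in $L$.

Finally, extend these motions periodically, shift them uniformly, and let $L\to\infty$ along the sequence which defines $\mu$. We check the hypotheses of Proposition \ref{compact}. The energy density is constant in time, and it converges to $e(\mu)$ because the Ruelle bound gives uniform integrability. No sphere is removed. Hypothesis (c) follows from \eqref{eq:Rent}, applied in cubes of side less than $L$. We obtain a weak solution on $[0,T)$ with initial law $\mu$, all of whose marginals satisfy $\Ru{2\zeta,1/2}$. This completes the proof of Theorem \ref{ruelleTH}.

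\end{document}
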